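\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cond}{\mathbf{c}}

\begin{document}

\title[The random Lorentz gas in higher dimensions]{Diffusion in the random Lorentz gas\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a billiard in $\R^d$, $d\ge3$, among uniformly convex and uniformly separated scatterers, with finite horizon. We prove that, when the scatterers have a stationary ergodic law, the trajectories satisfy a functional central limit theorem in almost every configuration, with a deterministic non-degenerate covariance. We assume nothing about the density, the mixing of the law, or the complexity of the singularities.

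The proof shows that, in every such billiard, the particle observed at suitable random times performs an exactly reversible random walk on the scatterers. It follows that every such billiard is transient, and that billiards in tubes and slabs are rationally ergodic, with return sequences of order $\sqrt n$ and $\log n$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $d\ge3$, and let a particle move with unit speed in $\R^d$, reflecting elastically off fixed convex scatterers. This is the {\it Lorentz gas}. When the scatterers are periodic, the collision map is a skew product $(x,z)\mapsto(T_0x,z+\phi(x))$, $z\in\Z^d$, over a compact billiard $T_0$. When they are random and stationary, it is still a skew product in infinite measure. But now the base records the scatterers seen from the particle, and it is not hyperbolic. We prove that the particle diffuses nonetheless.

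Fix $K>1$. A {\it table} is a family $\omega=\{O_a\}$ of convex bodies in $\R^d$, labelled by their centers of mass $a$, such that:
\begin{enumerate}[(i)]
\item each $\partial O_a$ is $C^2$, has principal curvatures in $[1/K,K]$, and has $K$-Lipschitz second fundamental form;
\item distinct scatterers are at distance at least $1/K$;
\item every segment of length $K$ contains a point at depth at least $1/K$ inside a scatterer.
\end{enumerate}
Condition (iii) is the {\it finite horizon} condition. Let $q(t)$ be the position of the particle at time $t$.

\begin{theorem}\label{thm clt}
Let $\PP$ be a probability on tables that is invariant and ergodic under a lattice of translations. There is a positive definite matrix $\Sigma$ with the following property. For $\PP$-almost every table, and for every initial distribution that is absolutely continuous with respect to Liouville measure, the process $(q(Lt)/\sqrt L)_{t\ge0}$ converges in law, as $L\to\infty$, to the Brownian motion with covariance $\Sigma$.
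\end{theorem}

For example, start with a periodic table and move or deform each scatterer independently by a small amount. Periodic tables exist in every dimension \cite{HZ}, and \cite{Es} gives an explicit one in $\R^3$.

The next result involves no randomness. Recall that a conservative ergodic map preserving a measure $m$ is {\it rationally ergodic} if, for some set $A$ of finite positive measure, the number $S_n$ of visits to $A$ up to time $n$ satisfies $\int_AS_n^2\,dm\le C(\int_AS_n\,dm)^2$. Its {\it return sequence} is then $m(A)^{-2}\int_AS_n\,dm$, see \cite{Aa}.

\begin{theorem}\label{thm polya}
Let $1\le p\le d$, let $\omega$ be a table invariant under a discrete subgroup $\Lambda\subset\R^d$ of rank $d-p$, and consider the billiard in $\R^d/\Lambda$.
\begin{enumerate}[\rm(a)]
\item If $p\ge3$, almost every trajectory tends to infinity. In particular, this holds for every table in $\R^d$.
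\item If $p\le2$, the collision map is conservative, ergodic and rationally ergodic. Its return sequence has order $\sqrt n$ if $p=1$, and $\log n$ if $p=2$.
\end{enumerate}
\end{theorem}

Both theorems follow from a structural statement. Let $T:M\to M$ be the collision map, $m$ its Liouville measure, and $M_a$ the set of collisions on $O_a$. Let $a_j$ be the scatterer hit at time $j$. Attach to the collisions independent uniform marks $\xi_j\in[0,1]$, which do not affect the motion. That is, let $\hat M_a=M_a\times[0,1]^\Z$, $\hat m=m\times{\rm Leb}^\Z$ and $\hat T=T\times{\rm shift}$.

\begin{theorem}\label{thm walk}
For every table there are sets $G_a\subset\hat M_a$, depending measurably and translation-equivariantly on the table, with the following properties. Here $G=\bigcup G_a$, and the constants depend on the table only through $d$ and $K$.
\begin{enumerate}[\rm(a)]
\item $\hat m(G_a)\ge c$. The points of $\hat M_a$ that do not visit $G$ at times $1,\ldots,n$ have measure at most $Ce^{-cn}$, and the same holds for negative times.
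\item Conditioned on $G_a$, the sequences $(a_j,1_G\circ\hat T^j)_{j<0}$ and $(a_j,1_G\circ\hat T^j)_{j>0}$ are independent.
\item Let $\cond(a,b)$ be the measure of the points of $G_a$ whose next visit to $G$ is in $G_b$. Then $\cond(a,b)=\cond(b,a)$, and for every $R>0$ and every finitely supported $f$
\begin{equation}\label{elliptic}
\sum_{|a-b|\le R}|f(a)-f(b)|^2\le C_R\sum_{a,b}\cond(a,b)|f(a)-f(b)|^2.
\end{equation}
\end{enumerate}
\end{theorem}

Thus the scatterers $X_0,X_1,\ldots$ hit at the successive visits to $G$ form a reversible Markov chain, with conductances $\cond(a,b)$ and stationary measure $\pi(a)=\hat m(G_a)$.

Cirilo, Lima and Pujals \cite{CLP} studied skew products in infinite measure over shifts of finite type. They asked when these are conservative, and they obtained rational ergodicity and limit theorems for a model with independent increments. For the planar periodic Lorentz gas, the functional central limit theorem is due to Bunimovich and Sinai \cite{BS}, and recurrence to Conze and Schmidt \cite{Co,Sc}. Lenci \cite{Le1,Le2} proved that recurrent planar gases are ergodic, and he studied the skew product of the random gas. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} proved diffusion for local perturbations of planar periodic tables. The survey \cite{DL} lists this as the only non-periodic case known at fixed density. See also \cite{AL,CL}, and \cite{LT} for vanishing density.

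Less is available for $d\ge3$, even for periodic tables. The theorem of B\'alint and T\'oth on decay of correlations \cite{BT} assumes subexponential complexity of the singularities, and the local ergodic theorem \cite{SC} is established in \cite{BCST} for algebraic scatterers. Almost sure recurrence of certain random tubes is proved in \cite{SLDC}. We do not use these results.

Several of our tools have precedents. We treat trajectories as solutions of a convex problem, in the spirit of \cite{BFK}, with a non-linear version of Wojtkowski's monotone quadratic form \cite{Wo}. Producing exact independence from random ranges of dependence is an idea from the theory of chains with long memory \cite{La,Ka} and from Ornstein--Zernike theory \cite{OV}. Our proof of connectivity uses the observation of Chernov and Sim\'anyi \cite{CS} that the normal vector of an invariant hypersurface must grow. The last step is the corrector method \cite{KV,DFGW}, with the decomposition of Lyons and Zheng \cite{LZ} and, as in \cite{BM}, the trace of the process on a good set.

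In \S\ref{sec prelim} we collect the geometric estimates. In \S\ref{sec count} we count itineraries, and this count replaces the complexity assumption. In \S\ref{sec cuts} we construct times at which past and future are independent given a finite word, and in \S\ref{sec connect} we show that these words communicate. Keeping only palindromic words gives Theorem \ref{thm walk}, in \S\ref{sec walk}. Theorems \ref{thm clt} and \ref{thm polya} are proved in \S\S\ref{sec clt} and \ref{sec polya}.

\section{Notation and preliminaries}\label{sec prelim}

Constants depend only on $d$ and $K$, unless a subscript says otherwise. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

Let $n(q)$ be the outer unit normal. Then $M_a=\{(q,v):q\in\partial O_a,\ |v|=1,\ v\cdot n(q)>0\}$ and $dm=v\cdot n\,dq\,dv$. We also regard $M_a$ as an open set of oriented lines. Then $m$ is the symplectic volume, $T$ is symplectic, and time reversal preserves $m$.

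By Blaschke's rolling theorem, at each $q\in\partial O_a$ the scatterer contains a tangent ball of radius $1/K$ and lies in a tangent ball of radius $K$. Hence
\begin{equation}\label{convex}
\langle q-q',n(q)\rangle\ge|q-q'|^2/2K,\qquad\forall\,q'\in O_a.
\end{equation}

\subsection{Trajectories and virtual trajectories}

A {\it word} is a sequence $a_0,\ldots,a_n$ in which consecutive scatterers are distinct and at distance at most $K$. Given points $q_j\in O_{a_j}$, {\it flight} $j$ is the segment $[q_j,q_{j+1}]$. Let $\tau_j\asymp1$ be its length and $v_j$ its direction. The points form a {\it virtual trajectory} if, for $0<j<n$, either $v_j=v_{j-1}$ or
\[
q_j\in\partial O_{a_j}\quad\text{and}\quad v_j-v_{j-1}=\lambda_jn(q_j)\ \text{ with }\lambda_j>0.
\]
In the first case put $\lambda_j=0$. These are the first order conditions for minimizing $\sum\tau_j$ over the solid bodies, with $q_0,q_n$ fixed. So every word carries a virtual trajectory with any prescribed endpoints. By compactness, infinite words also carry virtual trajectories.

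A flight is {\it transversal} if it leaves the boundary of its first scatterer transversally at $q_j$, and enters the second transversally at $q_{j+1}$. It is {\it legal} if, in addition, it meets no other scatterer. A virtual trajectory is {\it reflecting} if all its flights are transversal. In this case all $\lambda_j$ are positive and equal to $2|v\cdot n(q_j)|$, and we define $\lambda_0,\lambda_n$ by this formula. If all flights are legal, we have a billiard trajectory without tangencies, and we just say {\it trajectory}.

The {\it clearance} $\eps_j$ of a legal flight $j$ is the minimum of $1/K$, $\lambda_j$, $\lambda_{j+1}$, and the distance from the flight to the other scatterers. The lines that miss a scatterer by at most $s$ have measure $\lesssim s$. A trajectory can reach $\lesssim(1+|j|)^d$ scatterers in $|j|$ steps. Since $m$ is invariant,
\begin{equation}\label{linear}
m(M_a\cap\{\eps_j\le s\})\lesssim(1+|j|)^ds.
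\end{equation}
In particular, almost every point defines a bi-infinite trajectory, along which $1/\eps_j$ grows at most polynomially.

There are $H$ and $\lambda_*>0$ such that, among any $H$ consecutive collisions of a trajectory, one has $\lambda_j\ge\lambda_*$. Otherwise the trajectory would stay close to a segment of length $K$, contrary to (iii).

\subsection{Shadowing}

Let $x$ be a trajectory and $x'$ a virtual trajectory with the same word on $[0,n]$. Write $\delta q_j=q_j-q_j'$ and $\delta v_j=v_j-v_j'$. Let $P_j$ be the projection onto $v_j^\perp$, and put $\Delta_j=|\delta v_j|+|P_j\delta q_j|$.

\begin{lemma}\label{shadow}
There is $\kappa>0$ such that the following hold, with $e_j=e^{-\kappa j}|\delta q_0|+e^{-\kappa(n-j)}|\delta q_n|$.
\begin{enumerate}[\rm(a)]
\item $\Delta_j\lesssim e_j$.
\item Flight $j$ of $x'$ lies within $Ce_j$ of the union of flight $j$ of $x$, $O_{a_j}$ and $O_{a_{j+1}}$.
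\item Suppose $e_j\le c\eps_j$, and any endpoint of $x'$ that belongs to flight $j$ is a boundary point. Then this flight is legal, with clearance at least $\eps_j/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\langle\tau v-\tau'v',\delta v\rangle=\frac12(\tau+\tau')|\delta v|^2$, we can define
\begin{equation}\label{Q}
Q_j=\langle\delta q_j,\delta v_j\rangle+\tfrac14(\tau_j+\tau_j')|\delta v_j|^2
=\langle\delta q_{j+1},\delta v_j\rangle-\tfrac14(\tau_j+\tau_j')|\delta v_j|^2.
\end{equation}
Apply (\ref{convex}) at $q_j$, and also at $q_j'$ if $\lambda_j'>0$. This gives
\begin{equation}\label{kick}
\langle\delta q_j,\delta v_j-\delta v_{j-1}\rangle\ge\lambda_j|\delta q_j|^2/2K,
\end{equation}
and therefore
\begin{equation}\label{monotone}
Q_j-Q_{j-1}\gtrsim|\delta v_{j-1}|^2+|\delta v_j|^2+\lambda_j|\delta q_j|^2.
\end{equation}

Note that $|P_j\delta q_{j+1}-P_j\delta q_j|\lesssim|\delta v_j|$ and $|(P_j-P_{j-1})\delta q_j|\le2\lambda_j|\delta q_j|$. Use these bounds, starting from a collision with $\lambda\ge\lambda_*$, to get
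\[
\Delta_l^2\lesssim Q_{j+H}-Q_j,\qquad j\le l\le j+H.
\]
Also $|Q_l|\lesssim\Delta_l^2$, because $v_l\cdot\delta v_l=|\delta v_l|^2/2$. So, in $H$ steps, positive values of $Q$ grow by a factor $1+c$ in the future, and negative values grow by this factor in the past. By (\ref{Q}), $Q_0\ge-C|\delta q_0|^2$ and $Q_{n-1}\le C|\delta q_n|^2$. Thus
\begin{equation}\label{Qbounds}
-Ce^{-2\kappa j}|\delta q_0|^2\le Q_j\le Ce^{-2\kappa(n-j)}|\delta q_n|^2,
\end{equation}
and (a) follows. If $n\le H$, start the same estimates from an endpoint instead.

For (b), project flight $j$ of $x'$ onto the line of flight $j$ of $x$. This moves points by $O(\Delta_j)$. By convexity, any part of the image that lies beyond the flight of $x$ is within $O(\Delta_j)$ of an end scatterer. Part (c) follows from (b) and $|\lambda_j-\lambda_j'|\lesssim e_j$.
\end{proof}

Inequality (\ref{monotone}) holds for any reflecting $x$. So a reflecting virtual trajectory is determined by its word and its endpoints.

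\subsection{Jacobians}

Let $x$ be reflecting, and consider the wave front issued from $q_0$. Let $B_j^-,B_j^+$ be its curvature operators just before and after collision $j$. Identify the hyperplanes orthogonal to the velocity by means of the reflections. The classical mirror equations \cite{SC} are
\[
B_1^-=\tau_0^{-1}I,\qquad B_j^+=B_j^-+\mathcal K_j,\qquad B_{j+1}^-=\bigl(\tau_jI+(B_j^+)^{-1}\bigr)^{-1}.
\]
Here $\mathcal K_j$ is $\lambda_j$ times the second fundamental form of the scatterer, pulled back by the projection along $v_j$. Thus $\mathcal K_j\gtrsim\lambda_jI$ and $\|\mathcal K_j\|\gtrsim1/\lambda_j$. By the choice of $H$, along a trajectory we have $cI\le B_j^-\le CI$.

The Jacobian of the map from $v_0$ to the final transversal position is
\[
J(x)=\tau_0^{d-1}\prod_{0<j<n}\det(I+\tau_jB_j^+).
\]
So, for a fixed word,
\begin{equation}\label{liouville}
dv_0=\frac{\lambda_n}{2J}\,dq_n\ \text{ when $q_0$ is fixed},\qquad dm=\frac{\lambda_0\lambda_n}{4J}\,dq_0\,dq_n.
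\end{equation}
In particular, $J$ is invariant under time reversal.

Let $\bar B_j^\pm$ be the curvature operators of the front issued from $q_n$ along the reversed path. Multiplying the differentials gives $J(x)=J(x_{[0,j]})J(x_{[j,n]})\det(B_j^-+\mathcal K_j+\bar B_j^-)$. Hence every trajectory satisfies
\begin{equation}\label{split}
\frac1{J(x)}\lesssim\frac{\lambda_j}{J(x_{[0,j]})\,J(x_{[j,n]})},\qquad0<j<n.
\end{equation}

Now take the geometric mean of the two product formulas for $J$. We obtain
\begin{equation}\label{product}
dm=\psi_0\psi_1\cdots\psi_n\,dq_0\,dq_n,
\end{equation}
where
\[
\psi_j=\bigl[\det(I+\tau_jB_j^+)\det(I+\tau_{j-1}\bar B_j^+)\bigr]^{-1/2},\qquad 0<j<n,
\]
and $\psi_0=\frac12\lambda_0\tau_0^{(1-d)/2}$, $\psi_n=\frac12\lambda_n\tau_{n-1}^{(1-d)/2}$. These factors are symmetric under time reversal.

The {\it window} of radius $r$ at $j$ consists of the letters with index in $[j-r,j+r]$, together with any endpoint of $x$ whose index is in this range. To {\it agree} with the window means to have these letters and to end at these endpoints.

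\begin{lemma}\label{distortion}
There are $A\ge3$ and $h_0,\theta,r_0>0$ such that every finite trajectory $x$ has the following properties.
\begin{enumerate}[\rm(a)]
\item Suppose all $\lambda_j\ge h$, where $h\le h_0$. Move the endpoints along the boundaries by at most $h^A$. Then the new virtual trajectory $x'$ is reflecting, $\lambda_j'\ge\lambda_j/2$, and $\frac12\le J(x')/J(x)\le2$.
\item Suppose all flights in the window of radius $r\ge r_0$ at $j$ have clearance at least $e^{-\theta r}$. Then the flights adjacent to $j$ are legal in every virtual trajectory that agrees with the window. Every trajectory $x'$ that agrees with it has $\psi_j(x')\ge(1-e^{-\theta r})\psi_j(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $B\mapsto(\tau I+B^{-1})^{-1}$ sends a difference $B-B'$ to
\[
(I+\tau B)^{-1}(B-B')(I+\tau B')^{-1}.
\]
So one step of the mirror equations contracts differences by a factor $1-c$. When $\lambda_l\ge h$, this step and $\log\det(I+\tau_lB_l^+)$ are locally $h^{-C}$-Lipschitz in their data. Moreover $|\delta q_l|\lesssim(\Delta_{l-1}+\Delta_l)/h$, because $n(q_l)=(v_l-v_{l-1})/\lambda_l$.

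In (a), Lemma \ref{shadow} gives $\sum\Delta_l\lesssim h^A$, and so $|\log J(x')-\log J(x)|\lesssim h^{A-C}$. Take $A$ large.

In (b), it gives $\Delta_l\lesssim e^{-\kappa r/2}$ for $|l-j|\le r/2$. The fronts enter this range with bounded curvatures, or they start at a common endpoint. So $|\log\psi_j(x')-\log\psi_j(x)|\lesssim e^{C\theta r-cr}$. Take $\theta$ small. Legality follows from Lemma \ref{shadow}(c).
\end{proof}

\section{Counting itineraries}\label{sec count}

Let $E$ be a set of trajectories on $[0,n]$ that start on the same scatterer. Its {\it weight} is
\[
W(E)=\sum_{\text{words }u}\sup\{1/J(x):x\in E\text{ has word }u\},
\]
where $\sup\emptyset=0$. A word counts in full, however small the set of trajectories that realize it. By (\ref{liouville}), $m(E)\lesssim W(E)$. By (\ref{split}), weights are submultiplicative up to a constant. In particular, we may delete a first or last flight at the cost of a constant factor.

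\begin{lemma}\label{packing}
There is $A_1$ with the following property. Let $h$ be small. Suppose the trajectories in $E$ have all $\lambda_j\ge h$, and their initial conditions lie in a set of diameter $s\ge e^{-\kappa n}$. Then $W(E)\le h^{-A_1}s^{d-1}$.
\end{lemma}

\begin{proof}
Let $\rho=h^A$. After dividing $E$ into $\lesssim\rho^{1-d}$ parts, we can assume that all initial points lie within $\min(s,\rho)$ of a boundary point $q_*$.

For each word $u$, choose $x_u\in E$ that attains half of the supremum. Consider the virtual trajectories with word $u$ that go from $q_*$ to a boundary point within $\rho$ of the last point of $x_u$. Let $V_u$ be the set of their initial directions. By Lemma \ref{distortion}(a) and (\ref{liouville}), $V_u$ has measure $\gtrsim h\rho^{d-1}/J(x_u)$. By Lemma \ref{shadow}(a), all the $V_u$ lie in one ball of radius $Cs$. It remains to show that they are disjoint.

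Suppose virtual trajectories attached to $u\ne u'$ have the same initial direction. They coincide until a flight in which they aim at different scatterers. Say the target $O_b$ of $u$ comes first on this ray. The ray enters $O_b$ with $\lambda\ge h/2$, so it reaches depth $\gtrsim h^2$ in $O_b$. By Lemma \ref{shadow}(b), and since $\rho\le h^3$, the trajectory $x_{u'}$ passes through $O_b$. This is impossible.
\end{proof}

A nearly tangent collision breaks this argument, but it gains a factor $\lambda_j$ in (\ref{split}). The gain beats the loss if the meaning of ``nearly'' is chosen according to the trajectory.

\begin{lemma}\label{pressure}
For every $\gamma>0$, the set of all trajectories on $[0,n]$ that start on a given scatterer has weight at most $C_\gamma e^{\gamma n}$.
\end{lemma}

\begin{proof}
For $0<j<n$ let $l_j=\lfloor\log(2/\lambda_j)\rfloor$. For an integer $y$, let $N_y$ be the number of $j$ with $l_j\ge y$, and let $L_y$ be the sum of these $l_j$.

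Fix a large $y$, and prescribe these indices $j$ and their values $l_j$. Split the trajectory at these indices. Apply Lemma \ref{packing} to each piece, after deleting its two end flights. The trajectories with the prescribed data then have weight at most
\[
\exp\bigl(A_2y(N_y+1)-L_y\bigr),
\]
where $A_2$ is a constant.

Choose $y_0$ large with $\sum_{l\ge y_0}e^{-l/2}\le\gamma$. Then choose $y_1$ with $\gamma\sum_{y=y_0}^{y_1}1/y\ge2A_2^2y_0$. We claim that each trajectory has some $y\in[y_0,y_1]$ with
\begin{equation}\label{threshold}
A_2yN_y\le\gamma n+L_y/2.
\end{equation}
If not, then $N_y>\gamma n/(A_2y)$ for all these $y$. So $L_{y_0}\ge\sum_{y=y_0}^{y_1}N_y\ge2A_2y_0n$, and (\ref{threshold}) holds for $y_0$ after all.

Summing over $y$ and over the data that satisfy (\ref{threshold}), the total weight is at most
\[
y_1e^{A_2y_1+\gamma n}\Bigl(1+\sum_{l\ge y_0}e^{-l/2}\Bigr)^n\le C_\gamma e^{2\gamma n}.\qedhere
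\]
\end{proof}

Next we show that a small clearance is unlikely, whatever the past.

\begin{lemma}\label{near}
There is $\beta\in(0,\kappa)$ with the following property. Fix a point $q_0$ and a word $a_0,\ldots,a_j$, with $j\ge1$. Consider the trajectories $x$ on $[0,j+r]$ that have these data and $\eps_j\le e^{-\kappa r}$. Then
\[
\sum_{a_{j+1},\ldots,a_{j+r}}\ \sup_x\frac{\lambda_j}{J(x_{[j,j+r]})}\lesssim e^{-\beta r}.
\]
\end{lemma}

\begin{proof}
We can assume $r$ is large. Let $s=e^{-\kappa r}$ and $h=e^{-\alpha r}$, where $\alpha=\kappa/(2A_1+2d)$. By (\ref{split}) and Lemma \ref{pressure}, the trajectories with $\lambda_l<h$ for some $l\in[j,j+r)$ contribute $\lesssim rhe^{\alpha r/2}$.

In the remaining trajectories, flight $j$ passes within $s$ of one of boundedly many scatterers $O_b$. We claim that the lines of these flights are covered by $\lesssim s^{2-d}$ sets of diameter $Cs$.

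Let $w$ be the point of the flight closest to $O_b$, and $\nu$ the unit vector pointing from $O_b$ to $w$. By (ii), $w$ is at distance $\gtrsim1$ from the ends of the flight, so $\nu\perp v_j$. Fix a small constant $\eta$. After dividing into boundedly many classes, we can assume $b$ is fixed and $(w,v_j,\nu)$ is within $\eta$ of a fixed triple $(w_*,v_*,\nu_*)$. Let $y=w+tv_j$ be the intersection of the line with the hyperplane $w_*+v_*^\perp$. Then $|t|\lesssim\eta$.

Take two such trajectories. They have the same $q_0$ and the same word up to $j$, so $Q_{j-1}\ge0$. The computation in (\ref{Q}) and (\ref{kick}) gives $\langle y-y',\delta v_j\rangle\gtrsim|\delta v_j|^2$. Hence $|\delta v_j|\lesssim|y-y'|$. By convexity of $O_b$ we have $\langle w'-w,\nu\rangle\le s$, and so
\[
\langle y'-y,\nu\rangle=\langle w'-w,\nu\rangle+t'\langle v_j'-v_j,\nu\rangle\le s+C\eta|y-y'|.
\]
Exchanging the two trajectories, we get $|\langle y-y',\nu_*\rangle|\le s+C\eta|y-y'|$. So the line is determined up to $Cs$ once the $d-2$ coordinates of $y$ orthogonal to $v_*,\nu_*$ are known up to $s$. This proves the claim.

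Since $\lambda_j\ge h$, each set of the cover corresponds to points $(q_j,v_j)$ in a set of diameter $Cs/h$. Apply Lemma \ref{packing} on $[j,j+r-1]$. The contribution is $\lesssim s^{2-d}h^{-A_1}(s/h)^{d-1}\le s^{1/2}$.
\end{proof}

These lemmas can be applied in succession. Let $1\le j_1<\cdots<j_\ell$ with $j_i+r_i\le j_{i+1}$. Fix $q_0$, split at all the times $j_i$ and $j_i+r_i$, and sum over the letters from right to left. Use Lemma \ref{near} on the intervals $[j_i,j_i+r_i]$ and Lemma \ref{pressure} on the gaps. Integrating in $q_0$ gives
\begin{equation}\label{many}
m\bigl(M_a\cap\{\eps_{j_i}\le e^{-\kappa r_i}\text{ for all }i\}\bigr)\le C_\gamma^\ell\,e^{\gamma j_\ell}\,e^{-\beta\sum r_i}.
\end{equation}

\section{Cut times}\label{sec cuts}

Let $\theta_1=\theta/2$. Fix $0<\theta_0<\min(\theta_1,\kappa)$ so small that
\begin{equation}\label{theta}
4dA\theta_0<\beta\theta_1/(4\kappa).
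\end{equation}
Let $k\ge r_0$ be a large integer, with $e^{(\theta_1-\theta_0)k}>4$ and $e^{\theta_0k}>2K$. It will be fixed in Lemma \ref{peierls}. The {\it state} of a trajectory at time $t$ is the word $(a_{t-k},\ldots,a_{t+k})$.

\subsection{Exact independence}

Call a window at $j$ {\it certified} if the flights adjacent to $j$ are legal in every virtual trajectory that agrees with it. For a certified window of radius $r\ge1$, let $\psi_j^{(r)}$ be the infimum of $\psi_j$ over the finite trajectories that agree with it. Put $\psi_j^{(r)}=0$ if there are none, if the window is not certified, or if $r=0$.

Thus $\psi_j^{(r)}$ depends only on the window. Along a trajectory it increases with $r$, and along a finite trajectory it eventually equals $\psi_j$. For a bi-infinite trajectory, define $\psi_j$ as its limit. In both cases, the {\it radius} at $j$ is
\[
R_j=\min\{r\ge1:\psi_j^{(r)}\ge\xi_j\psi_j\}.
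\]
Call $t$ a {\it cut time} if $R_j\le k+|j-t|$ for all $j$. These definitions commute with the shift, with translations and with time reversal.

\begin{lemma}\label{independent}
Condition $\hat m$ on the event that $0$ is a cut time with state $\sigma$, assumed to have positive measure. Then $(a_j,R_j)_{j\le0}$ and $(a_j,R_j)_{j>0}$ are independent.
\end{lemma}

\begin{proof}
Let $N>k$, and let $R_j^N$ be the radii of the finite trajectory $x_{[-N,N]}$. By (\ref{product}), the joint density of its word, its endpoints and its radii is
\begin{equation}\label{density}
\prod_{|j|\le N}\Bigl(\psi_j^{(R_j^N)}-\psi_j^{(R_j^N-1)}\Bigr)\,dq_{-N}\,dq_N.
\end{equation}
No further constraint is needed. Indeed, if the product is non-zero then every $j$ has a certified window, so the virtual trajectory with these data is a trajectory.

Suppose $R_j^N\le k+|j|$ for all $j$. Then the windows at $j\le0$ lie in $[-N,k]$, and the windows at $j>0$ lie in $[-k,N]$. So, given $\sigma$, the density (\ref{density}) is a function of the past times a function of the future.

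Now let $N\to\infty$. Almost surely, $1/\eps_j$ and $1/(1-\xi_j)$ grow at most polynomially. By Lemma \ref{distortion}(b), $\psi_j(x_{[-N,N]})\to\psi_j$, and hence $R_j^N\to R_j$ almost surely. The same lemma gives $j_0=j_0(x,\xi)$ such that $R_j^N\le|j|$ whenever $j_0\le|j|\le N$. So the indicator of the cut event converges almost surely, and independence passes to the limit.
\end{proof}

Suppose $t$ is a cut time. Whether a later time is a cut time then depends only on $(R_j)_{j>t}$, and whether an earlier time is a cut time depends only on $(R_j)_{j<t}$. So the states at successive cut times form a Markov chain, and the Markov property includes the words between these times.

\subsection{Abundance of cut times}

Let $\tilde\eps_j=\min(\eps_j,1-\xi_j)$. Call a time $t$
\begin{align*}
&\text{{\it regular} if }\ \tilde\eps_j>e^{-\theta_1(k+|j-t|)}\ \text{ for all }j,\\
&\text{{\it very regular} if }\ \tilde\eps_j\ge e^{-\theta_0(k+|j-t|)}\ \text{ for all }j.
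\end{align*}
Very regular times are regular, and regular times are cut times. To see the latter, put $r=k+|j-t|$. Then $k+|l-t|\le2r$ for $|l-j|\le r$, so Lemma \ref{distortion}(b) gives $R_j\le r$.

\begin{lemma}\label{peierls}
If $k$ is large enough, the points of $\hat M_a$ with no very regular time in $[n,2n]$ have measure $\lesssim e^{-cn}$. The same holds for $[-2n,-n]$.
\end{lemma}

\begin{proof}
For each $t\in[n,2n]$ there is $j$ with $\tilde\eps_j<e^{-\theta_0(k+|j-t|)}$. By (\ref{linear}), the event that some such $j$ lies outside $[1,3n]$ has measure $\lesssim e^{-cn}$. Discard it.

Let $D=2\kappa/\theta_0$ and $k\ge D$. For $j$ and $t$ as above, the integer $r=\lfloor\kappa^{-1}\log(1/\tilde\eps_j)\rfloor$ satisfies $r\ge k/D$ and $|j-t|\le Dr$. By Vitali's covering lemma, we can select pairs $(j_i,r_i)$, $1\le i\le\ell$, such that the intervals $[j_i-Dr_i,j_i+Dr_i]$ are disjoint and $\sum r_i\ge n/(7D)$.

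For given pairs, (\ref{many}) and the independence of the marks bound the measure by $C_\gamma^\ell e^{3\gamma n-\beta\sum r_i}$. The sum over all choices of pairs is at most
\[
e^{3\gamma n-\beta n/(14D)}\Bigl(1+C_\gamma\sum_{r\ge k/D}e^{-\beta r/2}\Bigr)^{3n}.
\]
Take $\gamma=\beta/(100D)$, and then $k$ large. For $[-2n,-n]$, apply $\hat T^{-3n}$ and sum over the $\lesssim n^d$ possible scatterers.
\end{proof}

\section{Connectivity of the states}\label{sec connect}

Let $\mu_n(\sigma,\sigma')$ be the measure of the event that $0$ and $n$ are regular times with states $\sigma$ and $\sigma'$. Call two states {\it adjacent} if this number is positive for some $n\ge0$, in one order or the other.

Call $t$ a {\it good time} of a trajectory if $\eps_j\ge e^{-\theta_0(k+|j-t|)}$ for all $j\in\Z$. A {\it good state} is the state of some trajectory at a good time. We will prove that the good states lie in one component of the adjacency graph. First we show that a single trajectory is enough to create an adjacency.

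\begin{lemma}\label{thicken}
Let $z$ be a trajectory with $\inf_j\eps_je^{\theta_0|j|}>0$. Suppose that each of two times $t$ satisfies $\eps_j>2e^{-\theta_1(k+|j-t|)}$ for all $j$. Then the states of $z$ at these times are adjacent.
\end{lemma}

\begin{proof}
Let $N$ be large, $h=e^{-2\theta_0N}$ and $J=J(z_{[-N,N]})$. Move the endpoints of $z_{[-N,N]}$ by at most $h^A$. By Lemmas \ref{shadow} and \ref{distortion}(a), this gives a set $E$ of trajectories whose clearances on $[-N,N]$ are at least half those of $z$. By (\ref{liouville}), $m(E)\gtrsim h^{2dA}/J$.

Let $j\ge N$. Fix $q_{-N}$ and split at $N$ and $j$. Apply Lemma \ref{pressure} on $[N,j]$, and Lemma \ref{near} with $r=\lfloor\theta_1j/(2\kappa)\rfloor$. We get
\[
m\bigl(E\cap\{\eps_j\le e^{-\theta_1j/2}\}\bigr)\lesssim J^{-1}e^{-\beta\theta_1j/(4\kappa)}.
\]
Time reversal gives the same bound in the past. By (\ref{theta}), the sum of these bounds is less than $m(E)$ for large $N$. On the rest of $E$, the clearances satisfy the inequalities that make both times regular. The marks satisfy them with positive probability.
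\end{proof}

\begin{lemma}\label{connected}
In every table, all good states lie in one component.
\end{lemma}

\begin{proof}
Let $X\subset M$ be the set of trajectories whose good times are unbounded above and below. It is invariant, and it has full measure by Lemma \ref{peierls}. By Lemma \ref{thicken}, the states of $x\in X$ at its good times lie in one component $\mathcal C(x)$. Let $f$ be the indicator of a level set of $\mathcal C$. We will show that $f$ has bounded variation, and then that its derivative vanishes.

\medskip
\noindent{\bf Part 1.} Bounded variation.

Let $x,y\in X\cap M_a$ have $\lambda_0\ge h$ and $|x-y|\le\delta$, with $\delta$ small. Let $z$ be a virtual trajectory with the letters of $x$ for $j\le0$ and those of $y$ for $j\ge0$. Sending one end to infinity in (\ref{Qbounds}) gives $Q_{-1}(x,z)\ge0\ge Q_0(y,z)$. So, by (\ref{Q}) and (\ref{kick}), at time zero
\[
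\langle q^x-q^z,v^x-v^z\rangle\ge ch|q^x-q^z|^2,\qquad
\langle q^y-q^z,v^y-v^z\rangle\le-c|v^y-v^z|^2.
\]
The two left sides differ by $\lesssim\delta(\delta+|q^x-q^z|+|v^y-v^z|)$. Hence $(q^z,v^z)$ is within $C_h\delta$ of $x$ and $y$.

Let $E_\delta\subset M_a$ be the set where $\eps_j\le C_h'\delta e^{-\kappa|j|}$ for some $j$, with $C_h'$ large. By (\ref{linear}), $m(E_\delta)\lesssim C_h'\delta$. Suppose $x,y\notin E_\delta$, and apply Lemma \ref{shadow} on each side of zero. It shows that $\lambda_0(z)>0$, and then that $z$ is a trajectory. Its clearances are at least half those of $x$ in the past, and half those of $y$ in the future. So Lemma \ref{thicken} applies to $z$, with a very negative good time of $x$ and a very large good time of $y$. Therefore $f(x)=f(y)$.

Thus, in local charts, a translation by $\delta$ changes $f$ by $O(\delta)$ in $L^1$. So $f$ has locally bounded variation on $M$, and its variation on $M_a\cap\{\lambda_0\ge\lambda_*\}$ is bounded independently of $a$.

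\medskip
\noindent{\bf Part 2.} The derivative vanishes.

Write the symplectic gradient of $f$ as $\zeta\,\vartheta$, where $\vartheta$ is a positive measure and $\zeta$ is a unit vector field. On the open set $U$ where the next flight is legal, $T$ is a $C^1$ symplectic embedding and $f\circ T=f$. So $\zeta\circ T$ is parallel to $DT\zeta$ at $\vartheta$-almost every point of $U$, and
\begin{equation}\label{transport}
\vartheta(TE)=\int_E|DT\zeta|\,d\vartheta,\qquad E\subset U.
\end{equation}

Write a tangent vector as $(dq,dv)$, with both components orthogonal to the outgoing velocity, and let $Q=\langle dq,dv\rangle$. One step increases $Q$ by $\tau_0|dv|^2+\langle\mathcal K_1dq_1,dq_1\rangle$, which is positive. The linearized proof of Lemma \ref{shadow} shows that non-zero vectors with $Q\ge0$ grow exponentially. Let $E^+=\{Q(\zeta)\ge0\}$.

The set $M_a\setminus U$ lies in finitely many $C^1$ hypersurfaces, each formed by the rays tangent to one scatterer. On a $C^1$ hypersurface, the derivative of a function of bounded variation is normal to the hypersurface \cite[Theorem 3.77]{AFP}. In coordinates based at the point of tangency, the conormal is $n\cdot dq$, and its symplectic dual is $(0,\pm n)$. At the preceding collision this vector has $dq=-t\,dv$ with $t>0$, so $Q<0$. Hence $\vartheta(E^+\setminus U)=0$.

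It follows that (\ref{transport}) can be iterated indefinitely on $E^+$. For $x\in E^+\cap M_a$, let $t_n(x)\in[n,n+H)$ be the first time in this range with $\lambda\ge\lambda_*$. By Part 1,
\[
\int_{E^+\cap M_a}|DT^{t_n}\zeta|\,d\vartheta\lesssim n^d.
\]
The integrand grows exponentially, so Fatou's lemma gives $\vartheta(E^+)=0$. Time reversal sends vectors with $Q<0$ to vectors with $Q>0$. Thus $\vartheta=0$.

\medskip
So $\mathcal C$ is almost everywhere constant on each $M_a$. The constants agree for two scatterers joined by a legal flight, and such flights connect all the scatterers. Indeed, move a point along a path. Whenever its nearest scatterer changes, a ball with free interior touches two scatterers, and the chord between the contact points is legal. Hence $\mathcal C$ is almost everywhere constant.

Finally, let $\sigma$ be a good state. Lemma \ref{thicken}, with two equal times, gives $\mu_0(\sigma,\sigma)>0$. Almost every point counted here has a later very regular time. So $\sigma$ belongs to the constant component.
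\end{proof}

An {\it $L$-path} is a sequence of at most $L$ adjacencies, each with $n\le L$ and $\mu_n\ge1/L$.

\begin{lemma}\label{uniform}
For every $R$ there is $L$ such that, in every table, any two good states whose central letters are within distance $R$ are joined by a non-empty $L$-path.
\end{lemma}

\begin{proof}
Tables form a compact space under local $C^2$ convergence. Given a sequence of counterexamples with $L\to\infty$, translate the states near the origin and pass to a limit. We identify the scatterers along the sequence, and we can assume that the two states do not vary. Having a good time at $0$ is a closed condition, so the states are good in the limit table. There they are joined by a path, by Lemma \ref{connected}.

Each $\mu_n(\sigma,\sigma')$ is lower semicontinuous in the table. Indeed, the conditions with $|j|\le N$ are open. By (\ref{linear}), the other conditions remove a measure that tends to zero with $N$, uniformly in the table. So the path persists in nearby tables, with a fixed $L$. This is a contradiction.
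\end{proof}

\section{The reversible walk: proof of Theorem \ref{thm walk}}\label{sec walk}

Given $a$, let $O_b$ be the scatterer nearest to $O_a$, with ties broken lexicographically. The shortest segment between them is a trajectory of period two. Its point at distance $t$ from $O_b$ is at distance at least $\max(t,1/K-t)$ from the other scatterers. So its clearance is at least $1/2K$, and all its times are good. Let $\sigma_a=(\ldots,b,a,b,\ldots)$ be its state centered at $a$, and define
\[
G_a=\{0\text{ is a cut time with state }\sigma_a\}.
\]
Part (b) follows from Lemma \ref{independent}. Since $\sigma_a$ is a palindrome, time reversal preserves $G_a$. This gives $\cond(a,b)=\cond(b,a)$, and it reduces (a) to positive times.

Fix $R$ and take $L$ from Lemma \ref{uniform}. Let $\mathcal P$ be the set of the states $\sigma_a$. Let $\mathcal S$ be the set of states joined to $\mathcal P$ by a non-empty $L$-path. It contains all good states. Let $\pi(\sigma)$ be the measure of the event that $0$ is a cut time with state $\sigma$. Then $1/L\le\pi\lesssim1$ on $\mathcal S$. In the rest of this section, constants may depend on $R$.

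Observe the trajectory at the cut times whose state is in $\mathcal S$. By Lemma \ref{peierls}, these times are unbounded in both directions. So we obtain a Markov chain $P$ on $\mathcal S$ with stationary measure $\pi$. From every state, the number of collisions in one step has a uniformly exponential tail. By stationarity, for $F\in\ell^2(\mathcal S,\pi)$,
\[
\mathcal E(F):=\langle F,(I-P)F\rangle=\tfrac12\sum_{\sigma,\sigma'}\pi(\sigma)P(\sigma,\sigma')|F(\sigma)-F(\sigma')|^2.
\]
Each scatterer is the center of boundedly many states. So, by the pigeonhole principle, every $L$-path can be refined to a path of bounded length whose edges have $\pi(\sigma)P(\sigma,\sigma')\gtrsim1$ in one of the two directions. Summing along these paths gives
\begin{align}
\sum_{|a-b|\le R}|F(\sigma_a)-F(\sigma_b)|^2&\lesssim\mathcal E(F),\label{poincare1}\\
\|F\|^2&\lesssim\mathcal E(F)\quad\text{ if }F|_{\mathcal P}=0.\label{poincare2}
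\end{align}

Let $P'$ be $P$ killed on $\mathcal P$. It is a contraction, and (\ref{poincare2}) gives $\langle F,P'F\rangle\le(1-c)\|F\|^2$. Hence the lazy operator $(I+P')/2$ has norm at most $e^{-c}$. Apply its $n$-th power to the indicator of a ball of radius $n^2$ about the initial state. The chain leaves this ball within $n$ steps with probability $\lesssim ne^{-cn}$. So the lazy chain avoids $\mathcal P$ for $n$ steps with probability $\lesssim n^de^{-cn}$. The original chain does so with no greater probability. Since the durations of the steps have conditionally exponential tails, so does the number of collisions needed to reach $\mathcal P$. Together with Lemma \ref{peierls}, this proves (a).

Finally, let $f$ be finitely supported. Let $F(\sigma)$ be the expected value of $f(a)$, where $\sigma_a$ is the first state of $\mathcal P$ reached from $\sigma$ at a time $\ge0$. Then $F$ decays exponentially, $F(\sigma_a)=f(a)$, and $PF=F$ outside $\mathcal P$. Hence
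\[
\mathcal E(F)=\sum_{a,b}\cond(a,b)f(a)\bigl(f(a)-f(b)\bigr)=\tfrac12\sum_{a,b}\cond(a,b)|f(a)-f(b)|^2.
\]
Now (\ref{poincare1}) gives (\ref{elliptic}). \qed

\section{Functional central limit theorem: proof of Theorem \ref{thm clt}}\label{sec clt}

To simplify notation, we write the lattice as $\Z^d$. A function of $(\omega,a)$ or of $(\omega,a,b)$ is {\it covariant} if it is unchanged by simultaneous lattice translations. Give the pairs $(\omega,a)$, modulo the lattice, the law proportional to $\E\sum_{a\in[0,1)^d}\pi(a)\delta_{(\omega,a)}$. By Theorem \ref{thm walk}, $(\omega,X_n)$ is then a stationary reversible Markov chain.

For covariant $g$, let $\|g\|$ be the $L^2$ norm of $g(\omega,X_0,X_1)$. For bounded covariant $F$, let $\nabla F(a,b)=F(b)-F(a)$. Apply (\ref{elliptic}) to $F$ times the indicator of a large cube, take expectations, and divide by the volume. The boundary terms disappear, because the conductances decay exponentially. We get
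\begin{equation}\label{stationary}
\E\sum_{|a|,|b|\le R}|F(a)-F(b)|^2\le C_R\|\nabla F\|^2.
\end{equation}
In particular, invariant functions of the chain depend only on $\omega$. So the chain is ergodic.

\medskip
\noindent{\bf Part 1.} A martingale.

Project the function $b-a$ orthogonally onto the closure of the $\R^d$-valued gradients $\nabla F$. By (\ref{stationary}), the approximating gradients converge on all pairs of scatterers. So the projection has the form $\chi(b)-\chi(a)$, where $\chi$ is defined up to an additive constant. Let $a(z)$ be the center nearest to $z\in\Z^d$, with ties broken lexicographically. Then $\chi(a(z))-\chi(a(0))$ has mean zero, because this holds for each $F$.

Put $\Phi(a)=a-\chi(a)$. By orthogonality and reversibility, $\Phi(X_n)$ is a martingale. Its increments are stationary, ergodic and square integrable. Let $\Sigma_0$ be their covariance. For almost every table and every starting scatterer, the ergodic theorem gives the convergence of the averaged conditional covariances and the Lindeberg condition. By the martingale functional central limit theorem \cite{HH}, $\Phi(X_{\lfloor Nt\rfloor})/\sqrt N$ converges to the Brownian motion with covariance $\Sigma_0$.

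Suppose $e\cdot\Sigma_0e=0$. The function $e\cdot(b-a)$ is then a limit of gradients $\nabla F$. Inequality (\ref{stationary}) also holds for $u(a)=e\cdot a-F(a)$. To see this, apply (\ref{elliptic}) on large cubes to the bounded function $s^{-1}\exp(isu)$, whose increments have covariant moduli, and then let $s\to0$. It follows that $e\cdot\Phi$ is constant on the scatterers. But $e\cdot(\Phi(a(z))-\Phi(a(0)))$ has mean $e\cdot z$, so $e=0$. Thus $\Sigma_0$ is positive definite.

\medskip
\noindent{\bf Part 2.} Excursions from any set are small.

Let $\mathcal A$ be a covariant set of scatterers with positive probability. Start the stationary chain conditioned on $\mathcal A$, and let $\tau$ be its first return time to $\mathcal A$. Let $D_j$ be the mean jump from $X_j$, and put
\[
Y_n=\sum_{j<n}(X_{j+1}-X_j-D_j),\qquad Y_n^*=\sum_{j<n}(X_{j+1}-X_j+D_{j+1}).
\]
Then $2(X_n-X_0)=Y_n+Y_n^*+D_0-D_n$, and the $D_j$ are bounded.

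The process $Y$ is a martingale with stationary $L^2$ increments. By Doob's inequality and Kac's formula, $\max_{n\le\tau}|Y_n|$ is square integrable. The same argument applies to $\Phi(X_n)-\Phi(X_0)$. It also applies to $Y^*$. Indeed, time reversal preserves the law of an excursion modulo translations, and it turns the increments of $Y^*$ into those of $-Y$.

So the diameters of the successive excursions, for both $X$ and $\Phi(X)$, form stationary square integrable sequences. The largest of the first $N$ diameters is therefore $o(\sqrt N)$ almost surely.

\medskip
\noindent{\bf Part 3.} The correction $\chi$ is negligible.

Fix $R$ so large that $a(z')$ is within $R$ of $z$ whenever $|z-z'|\le1$. Let $\eta>0$ be small. By (\ref{stationary}), there is a bounded covariant $F$ such that $\chi'=\chi-F$ and
\[
g(z)=\max\{|\chi'(a)-\chi'(b)|:|a-z|,|b-z|\le R\}
\]
satisfy $\E g(0)\le\eta^2$. Let $g^*(z)$ be the supremum of the averages of $g$ over cubes centered at $z$. Wiener's maximal inequality gives $\PP[g^*(0)>\eta]\lesssim\eta$. So the set $\mathcal A=\{a(z):g^*(z)\le\eta\}$ has positive probability.

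Summing the $\ell^1$ Poincar\'e inequality over dyadic cubes about $z$ and $z'$ gives the standard bound
\[
|\chi'(a(z))-\chi'(a(z'))|\lesssim|z-z'|\bigl(g^*(z)+g^*(z')\bigr).
\]
Hence $|\chi(a)|\le C\eta|a|+O(1)$ on $\mathcal A$. Combining this with Part 2, almost surely
\[
\max_{n\le N}|X_n-\Phi(X_n)|\le2C\eta\max_{n\le N}|\Phi(X_n)|+o(\sqrt N).
\]
Since $\eta$ is arbitrary, $X$ satisfies the same limit theorem as $\Phi(X)$.

\medskip
\noindent{\bf Part 4.} Return to the billiard flow.

Take an absolutely continuous initial distribution and add the marks. The law of $(X_n)_{n\ge0}$ is then absolutely continuous with respect to that of the chain started from $\pi$. Approximate its density in $L^1$ by functions of finitely many steps. By the Markov property, the limit theorem still holds.

Let $t_n$ be the time of the flow at the $n$-th visit to $G$. Given the chain $(\omega,X_n)$, the words between the visits are independent, each with a law determined by its step. So the chain together with these words is ergodic. By Lemma \ref{shadow}, the table and the bi-infinite word determine the trajectory. Hence $t_n/n$ converges almost surely to a constant $\bar t\in(0,\infty)$. By Theorem \ref{thm walk}(a), $\max_{n\le N}(t_{n+1}-t_n)=O(\log N)$ almost surely. The particle has unit speed, so the theorem follows with $\Sigma=\Sigma_0/\bar t$. \qed

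\section{Transience and rational ergodicity: proof of Theorem \ref{thm polya}}\label{sec polya}

The sets $G_a$ are $\Lambda$-equivariant, so the walk descends to a reversible walk on $\omega/\Lambda$. Let $p_i$ be its transition probabilities and $\mathcal E$ its Dirichlet form.

Join two scatterers when their centers are within a large distance $R$. The resulting graph on $\omega/\Lambda$ has bounded degree and is roughly isometric to $\Z^p$. Its Dirichlet form is comparable to $\mathcal E$. One inequality follows from the exponential decay of the conductances. For the other, apply (\ref{elliptic}) to a $\Lambda$-periodic function restricted to many periods.

Compare with $\Z^p$ in the variational formula for the resolvent. Uniformly in $a$ and $n\ge2$,
\begin{equation}\label{green}
\sum_{i\ge0}\Bigl(1-\frac1n\Bigr)^ip_i(a,a)\asymp\sup_f\frac{f(a)^2}{\mathcal E(f)+\|f\|^2/n}\asymp\int_{[-1,1]^p}\frac{dy}{|y|^2+1/n}\asymp g_n,
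\end{equation}
where $g_n=\sqrt n$ if $p=1$, $g_n=\log n$ if $p=2$, and $g_n=1$ if $p\ge3$.

Fix $a$, and let $S_n$ count the visits to $M_a$ in the first $n$ collisions. Let $Z_i$ count those made during step $i$ of the walk. By Theorem \ref{thm walk}(a), $\E[Z_i^2\mid X_i=b]\lesssim e^{-c\,{\rm dist}(a,b)}$. By (\ref{green}), from any starting point the walk makes on average $\lesssim g_n$ visits to any given $b$ in $n$ steps. So $\E\sum_{i\le n}Z_i^2\lesssim g_n$ from any starting point, and the same holds for $\sum_{i\le n}Z_i$. The number of collisions before the first visit to $G$ has an exponential tail. Expanding the square and using the Markov property,
\begin{equation}\label{second}
\int_{M_a}S_n^2\,dm\lesssim g_n^2.
\end{equation}
If $p\ge3$, it follows that almost every trajectory hits each scatterer finitely many times. This proves (a).

Let $p\le2$. By (\ref{green}) the walk is recurrent. There are finitely supported functions $\varphi\to1$ with $\mathcal E(\varphi)\to0$. If $f$ is the indicator of a communicating class, then $\mathcal E(f\varphi)\le\mathcal E(\varphi)$, and the comparison of forms shows that $f$ is constant. So the walk is irreducible. Thus almost every orbit visits $G_a$ infinitely often, and the collision map is conservative.

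The words between successive visits to $G_a$, modulo $\Lambda$, are independent and identically distributed, and they determine the trajectory. So an invariant function is constant on $G_a$, and hence almost everywhere. This proves ergodicity.

Fix a small $\eta>0$. The first $\eta n$ steps of the walk take at most $n$ collisions, except with exponentially small probability. By the Markov property, any block of $\eta n$ steps contains on average no more visits to $a$ than the first one does. So (\ref{green}) gives $\sum_{i\le\eta n}p_i(a,a)\gtrsim g_n$, and therefore $\int_{M_a}S_n\,dm\gtrsim g_n$ for large $n$. Together with (\ref{second}), this proves (b). \qed

\begin{remark}
The constant $L$ of Lemma \ref{uniform} comes from compactness, so we obtain no explicit bounds on $\Sigma$. Conditions (ii) and (iii) are used throughout. In particular, our results do not cover Poisson scatterers, which overlap and have unbounded free flights. At a corner there is no analogue of the gain $\lambda_j$ in (\ref{split}).
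\end{remark}

\end{document}
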